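\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qv}{\mathbf{q}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\PH}{\overline{P}}

\title{Core Convergence in Two Sided Matching Markets\\ with Arbitrary Preference Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study school choice markets in which a Poisson number of students draw their preference lists and priority
scores independently from a common distribution. Existing proofs that such markets have essentially one stable
matching restrict the distribution or fix the number of schools.

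We determine when this holds without either restriction. If every school has at least $q\ge3$ seats and deferred
acceptance rejects the average student $r$ times, then the expected share of students with more than one stable
assignment is at most $\sqrt{2r/(q-2)}$. For lists of length $L$ the worst case is of order
$\min(1,\sqrt{L/q})$.

The proof rests on an exact solution of the finite market. Its highest cutoffs have the same distribution as the
cutoffs of a continuum market whose capacities are independent Gamma variables. As an application, we show that
under uniform preferences a single lottery minimizes the expected total rank among all priority lotteries that are
i.i.d.\ across students, in markets of every size. This proves the i.i.d.\ case of a conjecture of Knuth.
\end{abstract}

\section{Introduction}

A matching market may have many stable matchings, and the two sides rank them in opposite ways. In practice the
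choice among them seldom matters. Roth and Peranson~\cite{RP} found that changing the proposing side in the
medical match affects only about one applicant in a thousand. This phenomenon is called \emph{core convergence}.

There are two kinds of explanation. The first allows many small schools but imposes a special form on
preferences, such as lists sampled from one popularity distribution. The second allows general preferences but
fixes the number of schools, lets capacities tend to infinity, and excludes exceptional limits. A city with
hundreds of schools and strongly local preferences fits neither. The problem left open is whether large capacities
make the core small for \emph{every} distribution of preferences and priorities and \emph{every} number of
schools, and if so, how large they must be.

We settle this problem for markets with a Poisson number of students. Some uncertainty about the population is
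necessary, since the statement is false when the number of students is fixed (Example~\ref{ex:two}).

Our starting point is the inductive characterization of Alaei, Jain and Malekian~\cite{AJM} for markets with
non-transferable utilities. They show that a buyer's outcome at the lowest equilibrium is determined by the
\emph{highest} equilibrium of the market without her, and that the highest equilibrium can be recognized by a
tightness condition. In a Poisson market, the market without a given student is a fresh copy of the whole market.
Everything about her best stable assignment therefore follows from the distribution of the highest cutoffs. We
show that tightness allows this distribution to be computed exactly. Our results are as follows.

\begin{itemize}
\item Replace each capacity $q_w$ by an independent Gamma variable with mean $q_w$, and clear the continuum
market with these capacities. The resulting cutoffs have exactly the distribution of the highest cutoffs of the
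finite market. They also give the exact distribution of each student's assignment under deferred acceptance.

\item If all capacities are at least $q\ge3$ and the average student is rejected $r$ times, then the expected share
of students with several stable assignments is at most $\sqrt{2r/(q-2)}$. Preferences and priorities may be
correlated in any way, and the number of schools does not enter.

\item The bound is optimal up to a constant factor. With lists of length at most $L$ and growing capacities, the
core converges uniformly over all markets if and only if $L/q\to0$.

\item When students rank the schools uniformly at random, common priorities minimize the expected total rank among
all priority scores that are i.i.d.\ across students. Knuth conjectured this for every fixed priority matrix in the
one-to-one case. We do not settle that stronger statement.
\end{itemize}

\paragraph{Roadmap}
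Section~\ref{sec:prelim} sets up the model. Section~\ref{sec:vs} explains why the usual continuum approximation
does not answer the question. Section~\ref{sec:main} contains the characterization and the bounds on the core, and
Section~\ref{sec:tie} the application to tie-breaking. The remaining proofs are in the appendix.

\subsection{Related Work}

Immorlica and Mahdian~\cite{IM} proved core convergence in one-to-one markets where one side has short lists
sampled from a popularity distribution. Kojima and Pathak~\cite{KP} extended this to schools of bounded capacity.
Ashlagi, Kanoria and Leshno~\cite{AKL} proved it for uniform preferences when the two sides differ in size.
Lee~\cite{Lee} showed that, with common and independent private values, stable partners give nearly the same
utility. These results depend on the form of the preferences: Rheingans-Yoo~\cite{RY} showed that localized
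preferences can keep the core large in arbitrarily large markets. Our bound needs large capacities and i.i.d.\
priority scores, so it does not imply these results.

Azevedo and Leshno~\cite{AL} described stable matchings by cutoffs in a model with a continuum of students. For a
fixed set of schools they proved generic uniqueness, and convergence of finite markets to a limit whose stable
matching is unique. The work closest to ours is that of Arnosti~\cite{A22}. He accounts for finite capacities by
treating the interest in each school as a Poisson variable whose mean solves a deterministic fixed point equation.
His model is an approximation that agrees well with simulations. We draw the randomness first and clear the market
afterwards, and this turns out to be exact.

Several ingredients are known. Theorems~\ref{thm:tight} and~\ref{thm:loo} are the versions for cutoffs of the
tightness theorem and the inductive characterization in~\cite{AJM}. In stable matching, the first amounts to the
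absence of an exposed rotation~\cite{IL}, and part I of the second is the menu description of Gonczarowski,
Heffetz and Thomas~\cite{GHT}. We prove both for completeness. Our density computation follows the Kac--Rice
method of counting the solutions of random equations. An identity of the same kind without preferences or
priorities is Postnikov's formula~\cite{Pos}, which expresses the volume of a Minkowski sum of simplices through
sequences that satisfy a Hall condition.

Knuth's conjecture appears in~\cite{K76}; see also~\cite{K96}. Single and multiple lotteries have been compared in
large markets by Ashlagi and Nikzad~\cite{AN} and by Arnosti~\cite{A23}. Our comparison concerns the total rank
only, but it is exact in finite markets and covers every correlation between the schools' lotteries.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model}
There is a set $J$ of $m$ schools. School $w$ has $q_w\ge1$ seats, $\qv$ is the vector of capacities, and $\ev_w$
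is the $w$-th unit vector. The \emph{type} $\theta$ of a student consists of a strictly ordered list of acceptable
schools and a score $x_w$ at every school $w$. A higher score means a higher priority. The number of students is
Poisson with mean $N$, and their types are drawn independently from a distribution $\eta$. We assume only that ties
have probability zero, that is, no $x_w$ has an atom. After a monotone change of scale, each $x_w$ is uniform on
$[0,1]$.

A matching gives each student a listed school or the outside option $\emptyset$, within the capacities. It is
\emph{stable} if no student prefers a school that has an empty seat or has admitted someone with a lower score. A
\emph{stable assignment} of a student is an option she receives in some stable matching. Student-proposing deferred
acceptance gives every student her best stable assignment~\cite{GS}. Her \emph{rejections} are the listed schools
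that she prefers to it.

It is convenient to fill empty seats with \emph{dummy} students. The dummies of school $w$ list only $w$, and their
scores form an independent Poisson process of rate one on $(-\infty,0)$. They rank below all real students, so they
do not change the stable matchings of the real students. Let $X$ be the set of all real and dummy students. It is a
Poisson process, and we write $\lambda$ for its intensity measure. We write $X+\theta$ for $X$ with one more student
of type $\theta$. Almost surely no two of these students have the same score at a school, and we assume this
throughout.

\begin{definition}[Cutoffs and demand]
Let $P\in\R^J$. A student can \emph{afford} a listed school $w$ if $x_w\ge P_w$. Her \emph{demand} $d_\theta(P)$ is
the best school she can afford, or $\emptyset$ if there is none. The finite demand and the continuum demand for $w$
are
\[
 D^X_w(P)=\#\{\theta\in X: d_\theta(P)=w\},\qquad D_w(P)=\lambda\{\theta:d_\theta(P)=w\}.
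\]
The vector $P$ \emph{clears} $(X,\qv)$ if $D^X(P)=\qv$.
\end{definition}

The demands at a clearing vector form a stable matching. Conversely, every stable matching arises in this way:
take $P_w$ to be the lowest score admitted at $w$. There is a greatest clearing vector (Theorem~\ref{thm:tight}),
which we call the \emph{highest cutoffs} and denote by $\PH(X,\qv)$. It gives each student her worst stable
assignment.

\section{Continuum vs.\ Finite Markets}\label{sec:vs}

The usual approach replaces $D^X$ by its mean and solves $D(P)=\qv$. If the solution is unique and the market is
scaled up with $m$ fixed, the finite cutoffs converge to it~\cite{AL}. This gives no uniform bound, because the
solution need not be unique and may be very sensitive to the capacities.

\begin{example}\label{ex:two}
There are two schools with $q$ seats each. A student lists both, in a uniformly random order. Her score at her
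first choice is a uniform $x\in(0,1/2)$, and her score at her second choice is $1-x$. If $N=2q$, then $D(t,t)=\qv$
for every $t\in[0,1/2]$.

Suppose there are exactly $2q$ students, of whom $n_1\ge q$ prefer school 1. Order these $n_1$ students by their
score at school 1. One stable matching gives school 1 the top $q$ of them and sends everyone else to school 2.
Another gives school 2 the bottom $q$ of them and sends everyone else to school 1. All students who prefer school 2
are assigned differently in the two matchings. For large $q$ they make up about half of the market.
\end{example}

Thus no general bound holds for a fixed population. With a Poisson population, exact balance has probability of
order $1/\sqrt q$. Disjoint copies of the example then show that increasing the number of schools does not help.

One might hope that such coincidences are the only source of multiplicity. With many schools this is false. In the
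market of Theorem~\ref{thm:lower}, a constant share of the students can have several stable assignments with
constant probability, however large $q$ is. We therefore need a description of the finite market whose accuracy
does not depend on $m$ or on the sensitivity of $D$.

\section{Characterization of Stable Matchings}\label{sec:main}

The following theorem provides such a description. Here $\mathrm{Gamma}(k)$ is the distribution with density
$e^{-s}s^{k-1}/(k-1)!$ on $(0,\infty)$.

\begin{theorem}[Exact Characterization]\label{thm:exact}
For almost every $s\in(0,\infty)^J$, the equation $D(P)=s$ has exactly one solution $P^*(s)$. Let $S=(S_w)$ have
independent coordinates with $S_w\sim\mathrm{Gamma}(q_w)$. Then:
\begin{enumerate}
\item[I.] $\PH(X,\qv)$ has the same distribution as $P^*(S)$.
\item[II.] For every type $\theta$, her best stable assignment in $X+\theta$ has the same distribution as
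$d_\theta(P^*(S))$.
\end{enumerate}
\end{theorem}

The two parts can be read as follows.
\begin{itemize}
\item Part I moves all the randomness from the students to the capacities. The map $P^*$ does not depend on
$\qv$. Removing one seat thus changes only the distribution of one of $m$ independent variables.
\item Part II gives exact statistics for deferred acceptance. The expected number of students with type in a set
$B$ who are assigned to $w$ is $\E\big[N\eta\{\theta\in B:d_\theta(P^*(S))=w\}\big]$.
\end{itemize}
The last formula uses the Mecke equation~\cite[Chapter 4]{LP}: for measurable $f\ge0$ and $k\ge1$,
\begin{equation}\label{eq:mecke}
 \E\sum_{\substack{\theta_1,\dots,\theta_k\in X\\ \text{distinct}}}
 f(\theta_1,\dots,\theta_k,X\setminus\{\theta_1,\dots,\theta_k\})
 =\int \E f(\theta_1,\dots,\theta_k,X)\,\lambda(d\theta_1)\cdots\lambda(d\theta_k).
\end{equation}

Our answer to the core convergence problem is the next pair of theorems.

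\begin{theorem}[Core Convergence]\label{thm:core}
Suppose that $q_w\ge q\ge3$ for every school. For a type $\theta$, let $r(\theta)$ be her expected number of
rejections in $X+\theta$. Then
\[
 \Pr[\theta\text{ has more than one stable assignment in }X+\theta]\le\sqrt{\frac{2r(\theta)}{q-2}}.
\]
Consequently, the expected number of real students with more than one stable assignment is at most
$N\sqrt{2r/(q-2)}$, where $rN$ is the expected total number of rejections of real students.
\end{theorem}

If lists have length at most $L$, then $r\le L$. The dependence on $L$ cannot be improved.

\begin{theorem}[Lower Bound]\label{thm:lower}
There is an absolute constant $c>0$ with the following property. Whenever $7\le L\le cq$, there is a market with
all capacities equal to $q$ and lists of length at most $L$ in which the expected number of real students with more
than one stable assignment is at least $cN\sqrt{L/q}$.
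\end{theorem}

The proofs of Theorems~\ref{thm:exact} and~\ref{thm:core} use two deterministic facts about the highest cutoffs.

\begin{definition}[Tight cutoffs]
Fix $P$. A student is \emph{marginal} at $w$ if she demands $w$ and $x_w=P_w$. Her \emph{fallback} is the option
she would demand if $w$ were deleted from her list. The vector $P$ is \emph{tight} for $(X,\qv)$ if it clears
$(X,\qv)$, every school has a marginal student, and the map $\varphi:J\to J\cup\{\emptyset\}$ that sends each
school to the fallback of its marginal student has no cycle.
\end{definition}

\begin{theorem}[Tightness]\label{thm:tight}
Exactly one vector is tight for $(X,\qv)$. It is at least as large, in every coordinate, as any $P'$ with
$D^X(P')\ge\qv$. In particular it equals $\PH(X,\qv)$, and $\PH(X,\qv-\ev_w)\ge\PH(X,\qv)$ whenever $q_w\ge2$.
\end{theorem}

Informally, a cycle of fallbacks would let all its schools raise their cutoffs while staying full. Without a cycle,
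raising the cutoffs of any set of schools causes some student to leave that set.

\begin{theorem}[Adding One Student]\label{thm:loo}
Let $w=d_\theta(\PH(X,\qv))$.
\begin{enumerate}
\item[I.] The best stable assignment of $\theta$ in $X+\theta$ is $w$.
\item[II.] It is her only stable assignment if $w=\emptyset$, or if $q_w\ge2$ and she can afford $w$ at
$\PH(X,\qv-\ev_w)$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:lower}--\ref{thm:loo} are proved in the appendix. We now derive the bound on the core. By
Theorem~\ref{thm:loo}, a student has a second stable assignment only if removing one seat from her school would
make it unaffordable. By Theorem~\ref{thm:exact}, removing a seat is a small change of measure, and the changes at
different schools are independent.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $w_1,\dots,w_\ell$ be the list of $\theta$, best first. Let $R(P)$ be the number of listed schools that she
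prefers to $d_\theta(P)$. Thus $R(P)\ge k$ if and only if she can afford none of $w_1,\dots,w_k$. Put
$P^0=\PH(X,\qv)$ and $P^k=\PH(X,\qv-\ev_{w_k})$. Then $P^k\ge P^0$, so $R(P^k)\ge R(P^0)$.

Suppose $\theta$ has more than one stable assignment. By Theorem~\ref{thm:loo}, for some $k$ she demands $w_k$ at
$P^0$ and cannot afford it at $P^k$. For this $k$ we have $R(P^0)<k\le R(P^k)$. The probability $\pi$ that we want
to bound therefore satisfies
\begin{equation}\label{eq:union}
 \pi\le\sum_{k=1}^{\ell}\Big(\Pr[R(P^k)\ge k]-\Pr[R(P^0)\ge k]\Big).
\end{equation}

Write $S_w=S'_w+S''_w$, where all these variables are independent, $S'_w\sim\mathrm{Gamma}(q)$, and
$S''_w\sim\mathrm{Gamma}(q_w-q)$, with $S''_w=0$ if $q_w=q$. The density of $\mathrm{Gamma}(q-1)$ relative to
$\mathrm{Gamma}(q)$ is $(q-1)/s$. Define
\[
 \xi_k=\frac{q-1}{S'_{w_k}}-1,\qquad R^*=R(P^*(S)).
\]
Weighting by $1+\xi_k$ lowers the parameter of $S_{w_k}$ by one and leaves the other coordinates unchanged. Apply
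Theorem~\ref{thm:exact} to the capacities $\qv-\ev_{w_k}$ and $\qv$. It shows that the $k$-th term of
\eqref{eq:union} equals $\E[\xi_k\one\{R^*\ge k\}]$. It also gives $\E R^*=r(\theta)$. Hence
\[
 \pi\le\E\sum_{k=1}^{R^*}\xi_k .
\]

The schools on the list are distinct, so the $\xi_k$ are i.i.d. They have mean zero and variance
$\sigma^2=1/(q-2)$. The index $R^*$ may depend on all of them, but for every $\varepsilon>0$,
\[
 \sum_{k=1}^{R^*}\xi_k\le\varepsilon R^*+\max_{0\le j\le\ell}\sum_{k=1}^{j}(\xi_k-\varepsilon).
\]
Kingman's inequality~\cite{Kin} states that a random walk started at zero, with i.i.d.\ steps of mean
$-\varepsilon$ and variance $\sigma^2$, has expected maximum at most $\sigma^2/(2\varepsilon)$. Thus
$\pi\le\varepsilon r(\theta)+\sigma^2/(2\varepsilon)$. The infimum over $\varepsilon$ is
$\sqrt{2\sigma^2r(\theta)}$, which proves the first claim.

By \eqref{eq:mecke} with $k=1$, the expected number of real students with several stable assignments is
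$N\int\pi\,d\eta$, and $r=\int r(\theta)\,d\eta$. The second claim follows from Jensen's inequality.
\end{proof}

It remains to prove the characterization.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Part II follows from part I and Theorem~\ref{thm:loo}. For part I, we compute the density of the tight vector by
summing over its marginal students. The condition that the fallbacks have no cycle turns this sum into the
Jacobian determinant of $D$. A change of variables then finishes the proof.

\emph{Step 1: the Jacobian of $D$.} Moving one cutoff by $\delta$ changes the demand of a set of types of
$\lambda$-measure at most $\max(N,1)\delta$. So $D$ is Lipschitz, and hence differentiable almost everywhere.

Consider the types that have a score at $w$, namely the real types and the dummies of $w$. On these types,
disintegrate $\lambda$ by that score as $\int_{-\infty}^1\kappa_w(t,\cdot)\,dt$, where $\kappa_w(t,\cdot)$ is a
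finite measure concentrated on $\{x_w=t\}$. For $v\in J\cup\{\emptyset\}$ with $v\ne w$, let $B_{wv}(P)$ be the set
of types that list $w$, prefer $w$ to $v$, and would demand $v$ at $P$ if $w$ were deleted from their list. This set
does not depend on $P_w$. Define
\[
 a_{wv}(P)=\kappa_w(P_w,B_{wv}(P)).
\]
A type in $B_{wv}(P)$ demands $w$ if $x_w\ge P_w$, and demands $v$ otherwise. The demand of a type that lies in none
of these sets does not depend on $P_w$. So, with the other cutoffs fixed and $P_w<1$,
\[
 D_w(P)=\sum_{v\ne w}\int_{P_w}^1\kappa_w(t,B_{wv}(P))\,dt,\qquad
 D_v(P)=\text{const}-\int_{P_w}^1\kappa_w(t,B_{wv}(P))\,dt,
\]
where the second formula holds for each school $v\neq w$. By Fubini's theorem, for almost every
$P\in(-\infty,1)^J$,
\[
 -\frac{\partial D_w}{\partial P_w}=\sum_{v\ne w}a_{wv}(P),\qquad
 -\frac{\partial D_v}{\partial P_w}=-a_{wv}(P).
\]
These are the entries of the Laplacian of the digraph on $J\cup\{\emptyset\}$ with arc weights $a_{wv}$, with the
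row and column of $\emptyset$ deleted. The directed matrix-tree theorem gives
\begin{equation}\label{eq:tree}
 |\det\nabla D(P)|=\sum_{\varphi}\prod_{w\in J}a_{w\varphi(w)}(P),
\end{equation}
where $\varphi$ ranges over the maps $J\to J\cup\{\emptyset\}$ without a cycle.

\emph{Step 2: the density of the highest cutoffs.} Given distinct students $(\theta_w)_{w\in J}$ of $X$, let $P_w$
be the score of $\theta_w$ at $w$. Then $P$ is tight, with these students as its marginal students, if and only if
\begin{enumerate}
\item[(a)] for some $\varphi$ without a cycle, $\theta_w\in B_{w\varphi(w)}(P)$ for every $w$; and
\item[(b)] for every $w$, exactly $q_w-1$ of the remaining students demand $w$ at $P$.
\end{enumerate}
The map $\varphi$ in (a) is unique when it exists. By Theorem~\ref{thm:tight}, exactly one tuple satisfies (a) and
(b), and its vector $P$ is $\PH(X,\qv)$.

For fixed $P$, the sets $\{\theta:d_\theta(P)=w\}$ are disjoint. So the counts $D^X_w(P)$ are independent Poisson
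variables with means $D_w(P)$. The probability that they equal $q_w-1$ for every $w$ is $\gamma(D(P))$, where
\[
 \gamma(s)=\prod_{w\in J}\frac{e^{-s_w}s_w^{q_w-1}}{(q_w-1)!}
\]
is the density of $S$. Let $g\ge0$ be measurable. Apply \eqref{eq:mecke} with $k=m$ to $g(P)$ times the indicator
of (a) and (b), and disintegrate each $\theta_w$ by its score at $w$. For fixed $P$ and $\varphi$, condition (a)
restricts each $\theta_w$ separately, and contributes $\prod_wa_{w\varphi(w)}(P)$. Using \eqref{eq:tree}, we obtain
\begin{equation}\label{eq:density}
 \E\,g(\PH(X,\qv))=\int_{(-\infty,1)^J}g(P)\,\gamma(D(P))\,|\det\nabla D(P)|\,dP .
\end{equation}

\emph{Step 3: the change of variables.} The area formula~\cite[Section 3.3]{EG} states that
$\int h\,|\det\nabla D|\,dP=\int\sum_{P:D(P)=s}h(P)\,ds$ for Lipschitz $D$ and measurable $h\ge0$. If $s$ has
positive coordinates, every solution of $D(P)=s$ lies in $(-\infty,1)^J$. So \eqref{eq:density} becomes
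\begin{equation}\label{eq:area}
 \E\,g(\PH(X,\qv))=\int_{(0,\infty)^J}\gamma(s)\sum_{P:D(P)=s}g(P)\,ds .
\end{equation}

For every $s\in(0,\infty)^J$ there is at least one solution. Indeed, on the box $\prod_w[-s_w,1]$, the continuous
function $D_w-s_w$ is nonnegative on the face $P_w=-s_w$, because of the dummies, and negative on the face $P_w=1$.
By the Poincar\'e--Miranda theorem these $m$ functions have a common zero.

Now take $g=1$ in \eqref{eq:area}. The number of solutions is always at least one, and its mean under the positive
density $\gamma$ is one. Hence it equals one for almost every $s$. The right side of \eqref{eq:area} is therefore
$\E\,g(P^*(S))$.
\end{proof}

\section{Application to Tie-Breaking}\label{sec:tie}

When schools have no priorities of their own, a district must generate them by lottery. It can draw one number per
student for all schools, draw an independent number for each school, or use any correlation in between. We show
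that under uniform preferences the first rule is optimal for the total rank.

\paragraph{Model}
In this section the number of students is a fixed integer $n$, and $m$ and $\qv$ are arbitrary. Each student lists
all $m$ schools in a uniformly random order, independently of her scores. The score vectors are i.i.d.\ across
students, with any joint distribution that has uniform marginals. The \emph{total rank} is the sum, over matched
students, of the position of the assigned school on the student's list. The number of matched students is always
$\min(n,\sum_wq_w)$.

\begin{theorem}\label{thm:tie}
The expected total rank under student-proposing deferred acceptance is minimized when each student has the same
score at all schools. In particular, with $n$ schools of capacity one it is at least $(n+1)H_n-n$, where
$H_n=1+\frac12+\dots+\frac1n$.
\end{theorem}

\begin{proof}
Fix one student, and let $P$ be the highest cutoffs of the market formed by the other $n-1$ students and the
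dummies. These cutoffs are independent of her type. Let $A$ be the set of schools she can afford at $P$, and let
$K=|A|$. Theorem~\ref{thm:loo} is deterministic, so it applies here and shows that she receives her favourite
school in $A$. Given $A\ne\emptyset$, this school is uniform in $A$, and its expected position on her list is
$(m+1)/(K+1)$.

Let $\rho_w(P)=\E[\one\{w\in A\}/K]$, where the expectation is over her scores and $0/0=0$. Order the schools as
$\tau_1,\dots,\tau_m$ by decreasing $\rho_w(P)$. For $K\ge1$,
\begin{equation}\label{eq:rank}
 \frac1{K+1}=\frac1K\sum_{k=1}^K\frac1{k(k+1)}\ge\frac1K\sum_{k:\tau_k\in A}\frac1{k(k+1)}.
\end{equation}
So, given $P$, her expected contribution to the total rank is at least $(m+1)G(P)$, where
\[
 G(P)=\sum_{k=1}^m\frac{\rho_{\tau_k}(P)}{k(k+1)} .
\]
With a common score, we may order the schools by increasing cutoff. Then $A$ is always an initial segment, and
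\eqref{eq:rank} is an equality. It therefore suffices to show that $\E\,G(P)$ does not depend on the score
distribution.

Consider first the Poisson market with mean $N$. Here $D_w(P)=N\rho_w(P)+\max(-P_w,0)$. Suppose that $D(P)=s$.
\begin{itemize}
\item If no cutoff is negative, then $N\rho_w=s_w$ for all $w$, and $\sum_ws_w\le N$.
\item If some cutoff is negative, then every student can afford a school, so $\sum_wN\rho_w=N<\sum_ws_w$. Let
$t=N\,\E[1/K]$. A school with a negative cutoff has $N\rho_w=t<s_w$. Any other school has $N\rho_w=s_w\le t$. Thus
$N\rho_w=\min(s_w,t)$, where $t$ is the unique solution of $\sum_w\min(s_w,t)=N$.
\end{itemize}
So $G(P^*(s))$ is a function of $s$ and $N$ alone. By Theorem~\ref{thm:exact}, the Poisson expectation of $G$ does
not depend on the score distribution. This expectation equals $e^{-N}\sum_jG_jN^j/j!$, where $G_j\in[0,1]$ is the
expectation of $G$ in the market with exactly $j$ real students. Since this holds for all $N>0$, each coefficient
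$G_j$ is independent of the score distribution. Take $j=n-1$.

Finally, with $n$ schools of capacity one and a common score, the students choose in order of score from
$K=n,n-1,\dots,1$ schools. The expected total rank is $\sum_{K=1}^n(n+1)/(K+1)=(n+1)H_n-n$.
\end{proof}

Knuth's conjecture asks for the last bound when the priority matrix is fixed. The order $\tau$ in our proof
depends on the score distribution, and the argument does not extend to that case.

\appendix
\section{Omitted Proofs}

For $T\subseteq J$, write $q(T)=\sum_{w\in T}q_w$. To raise a cutoff \emph{slightly} means to raise it by an amount
so small that only a student whose score equals the old cutoff is affected.

\begin{lemma}[Substitution]\label{lem:sub}
Let $P,P'$ be cutoff vectors and let $T=\{w:P'_w>P_w\}$. A student who demands a school in $T$ at $P'$ also demands
a school in $T$ at $P$.
\end{lemma}

\begin{proof}
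Suppose she demands $w\in T$ at $P'$. She can afford $w$ at $P$, so at $P$ she demands $w$ or a better school $v$.
In the second case $v$ is affordable at $P$ but not at $P'$, so $v\in T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
We first construct a tight vector. Consider the vectors $P$ with $D^X(P)\ge\qv$ in which each $P_w$ is the score of
some student at $w$ and is at least the $q_w$-th highest dummy score there. There are finitely many such vectors,
and the vector of these dummy scores is one of them. Let $P$ be a maximal one.

No set of cutoffs of $P$ can be raised slightly while keeping $D^X\ge\qv$. Otherwise we could round the raised
cutoffs up to the next scores, which leaves demand unchanged and contradicts maximality.

Raising $P_w$ slightly affects only the student with score $P_w$, and cannot reduce the demand for any other school.
So this student demands $w$, and $D^X_w(P)=q_w$. Thus $P$ clears the market and every school has a marginal student.
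The marginal students are distinct, since they demand different schools.

Suppose that $\varphi$ has a cycle, and raise the cutoffs on it slightly. Each marginal student on the cycle loses
access only to her own school, and moves to her fallback. Each school on the cycle loses one student and gains one,
so $D^X$ is unchanged. This is a contradiction. Hence $P$ is tight.

Now let $P$ be any tight vector and let $D^X(P')\ge\qv$. Suppose that $T=\{w:P'_w>P_w\}$ is nonempty. Exactly $q(T)$
students demand a school in $T$ at $P$, and at least $q(T)$ do so at $P'$. By Lemma~\ref{lem:sub}, they are the same
students.

Since $\varphi$ has no cycle, some $w\in T$ has $\varphi(w)\notin T$. The marginal student of $w$ must demand some
$v\in T$ at $P'$. She cannot afford $w$ at $P'$, so $v\ne w$. She can afford $v$ at $P$, so her fallback
$\varphi(w)$ is a school at least as good as $v$. As $\varphi(w)\notin T$, it is strictly better than $v$ and still
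affordable at $P'$. This contradicts her demand at $P'$.

Hence $P'\le P$. Applying this to two tight vectors gives uniqueness. The last assertion follows because
$D^X(\PH(X,\qv))=\qv\ge\qv-\ev_w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loo}]
Write $P=\PH(X,\qv)$. Suppose that $P'$ clears $(X+\theta,\qv)$ and that $\theta$ demands at $P'$ a school $v$ she
prefers to $w$. Then $v$ belongs to $T=\{u:P_u>P'_u\}$. By Lemma~\ref{lem:sub}, with $P$ and $P'$ interchanged, the
$q(T)$ students of $X$ who demand a school in $T$ at $P$ also do so at $P'$. Together with $\theta$ they exceed the
capacity of $T$, a contradiction. So no stable assignment of $\theta$ is better than $w$.

If $w=\emptyset$, this proves both parts. Otherwise, follow the path $w,\varphi(w),\varphi(\varphi(w)),\dots$ until
it reaches $\emptyset$, and raise the cutoffs on it slightly. Each marginal student on the path moves to her
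fallback, so the demand of $X$ becomes $\qv-\ev_w$. The score of $\theta$ at $w$ is strictly above $P_w$, so she
still demands $w$. The new cutoffs clear $(X+\theta,\qv)$, which proves part I.

For part II, let $P'=\PH(X,\qv-\ev_w)$ and suppose that $\theta$ can afford $w$ at $P'$. Since $P'\ge P$, she
demands $w$ at $P'$. Adding her changes neither the marginal students nor their fallbacks. So $P'$ is tight for
$(X+\theta,\qv)$, and by Theorem~\ref{thm:tight} it gives her worst stable assignment. This assignment is also $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We place the schools on a circle. Most students can be moved around it without changing any school's enrollment. A
small group of students who list only one school absorbs the fluctuation in the population.

\emph{The market.} Let $m=L$ and $Z=4\sqrt{mq}$. The schools are the integer points of the circle $\R/m\mathbb Z$.
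There are two independent groups of students.
\begin{itemize}
\item The number of \emph{regular} students is Poisson with mean $mq-Z/2$. Each has a uniform position $y$ on the
circle. Her score at $w$ is $(w-y)\bmod m\in[0,m)$, and she lists all schools in increasing order of score.
\item The number of \emph{local} students is Poisson with mean $Z$. They list only school $0$, where their scores
are uniform on $[m/3,2m/3]$. Their other scores are irrelevant; take them uniform on $[0,m)$.
\end{itemize}
We work with these scores without rescaling them. As $c\to0$, we have $Z\to\infty$ and $Z/q\to0$, uniformly over
$7\le m\le cq$. Below, $o(1)$ refers to this limit. Note that $N=mq+Z/2\le2mq$.

\emph{A good event.} Let $n$ be the number of regular students and let $k=mq-n$. Then $k$ has mean $Z/2$ and
variance at most $Z^2/16$. By Chebyshev's inequality, $Z/8\le k\le7Z/8$ with probability at least $5/9$. Condition
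on such a value of $k$.

With probability $1-o(1)$ there are at least $k$ local students. Let $a$ be the $k$-th highest local score, and put
$h=m/(3Z)$. The local scores form a Poisson process of rate $1/h$ on their interval. So, given $a$, with
probability at least $e^{-1}$ none of them lies in $[a-h,a)$.

Given $k$ and the local students, the $n=(1-o(1))mq$ regular positions are independent and uniform. With
probability $1-o(1)$, both of the following hold.
\begin{enumerate}
\item[(i)] The number of regular students in every arc $I$ is within $mq/6$ of $q|I|$. This follows from the
Glivenko--Cantelli theorem.
\item[(ii)] The arc $(-a,-a+h]$ contains at least $j=\lceil Z/100\rceil$ regular students. This count is binomial
with mean $(1-o(1))Z/48$.
\end{enumerate}
For small $c$, all these events occur together with probability at least $1/10$. Also $h\le m/6$ and $j+k\le q$.
Assume from now on that they occur.

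\emph{A family of clearing vectors.} Repeat the regular positions periodically on the real line. For
$p\in[a-h,a]$, put $b_0=-p$. For $1\le w<m$, let $b_w$ be the position of the $(wq)$-th regular student strictly to
the right of $b_0$. Extend by $b_{w+m}=b_w+m$. Since $n=mq-k>(m-1)q$, this sequence is increasing.

Define the cutoffs $P_w=w-b_w$. By (i), $|b_w-b_0-w|\le m/6$ for $0\le w<m$, and so $0\le P_w\le5m/6$. In
particular $P_w+1<m$.

Consider a regular student at $y\in(b_{w-1},b_w]$. We have $P_w\le w-y<P_{w-1}+1<m$. So her score at $w$ is $w-y$,
and she can afford $w$. The schools she prefers to $w$ are the integers $v$ with $y\le v<w$. Her score at such a
school is $v-y<v-b_v=P_v$. Hence she demands $w$.

Each of the schools $1,\dots,m-1$ is thus demanded by $q$ regular students. School $0$ is demanded by the remaining
$q-k$ regular students and by the $k$ local students with score at least $p$. So $P$ clears the market for every
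$p\in[a-h,a]$.

\emph{Two stable matchings.} Compare $p=a$ with the value of $p$ for which $b_0$ is the position of the $j$-th
regular student to the right of $-a$. By (ii), this value lies in $[a-h,a]$. Every boundary $b_w$ moves past exactly
$j$ students, and each school holds at least $q-k\ge j$ regular students. So $mj$ students are assigned differently
in the two stable matchings. The expected number of students with several stable assignments is therefore at least
\[
 \frac1{10}\cdot\frac{mZ}{100}=\frac{mq}{250}\sqrt{\frac mq}\ge\frac N{500}\sqrt{\frac Lq}.
\]
Taking $c\le1/500$ sufficiently small completes the proof.
\end{proof}

\end{document}
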